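\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\fg{\mathfrak g}
\newcommand\fz{\mathfrak z}
\newcommand\fm{\mathfrak m}
\newcommand\fa{\mathfrak a}
\newcommand\fc{\mathfrak c}
\newcommand\fs{\mathfrak s}
\newcommand\fl{\mathfrak l}
\newcommand\bC{{\mathbb C}}
\newcommand\bA{{\mathbb A}}
\newcommand\CO{{\mathcal O}}
\newcommand\CH{{\mathcal H}}
\newcommand\CE{{\mathcal E}}
\newcommand\CA{{\mathcal A}}
\newcommand\CR{{\mathcal R}}
\newcommand\wht[1]{{\widehat{#1}}}
\newcommand\wti[1]{{\widetilde{#1}}}
\newcommand\ovl[1]{{\overline{#1}}}
\newcommand\ep{\varepsilon}
\newcommand\gr{\operatorname{gr}}
\newcommand\WF{\operatorname{WF}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{definition}{Definition}

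\numberwithin{equation}{subsection}

\begin{document}

\title{Unitary representations and finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a necessary condition for unitarity which holds for every real semisimple group: one of the finite dimensional $W$-algebra modules attached to an irreducible unitary representation is itself unitary. For a complex group this forces these modules to be one dimensional. We deduce that an irreducible representation of a complex simple group whose associated orbit is rigid is unitary if and only if it is unipotent. More generally, leaving aside one orbit in $E_8$, if the annihilator of a unitary representation of such a group is multiplicity free, then it is induced from a unipotent ideal.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\begin{small}
\tableofcontents
\end{small}

\section{Introduction}\label{sec:1}

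\subsection{}\label{sec:1.1}
This paper concerns the question whether the unipotent representations are the only building blocks of the unitary dual.

For spherical representations of split $p$-adic groups the answer is known. The last case, type $E$, was settled by Barbasch and Ciubotaru \cite{BC}. A unitary real parameter has the form $h/2+\nu$, where $h/2$ is the parameter of a unipotent representation. Apart from a short list of exceptions, the range of $\nu$ is governed by the centralizer $\fz(e,h,f)$. By the theorems of Barbasch and Moy (see \cite{BM}), the whole argument takes place in finite dimensional modules.

For real and complex groups a similar answer was conjectured by Vogan \cite{V3}. Much is now known in the direction of existence: the unipotent representations of complex groups defined in \cite{LMM} are unitary (\cite{DM2}), and so are the members of real Arthur packets (\cite{AIMV}; see also \cite{Yu}). Exhaustion has been obtained by classifying the unitary dual one group at a time, for example for $GL(n)$ in \cite{V2}, for complex groups of rank two in \cite{Du}, and for complex classical groups in \cite{Ba}. The generic spherical case is treated in \cite{Ci}. Among the general restrictions, the closest to ours are Vogan's theorem that the annihilator of an irreducible unitary representation of a complex group is completely prime (\cite{V1}), and the bound on infinitesimal characters of \cite{DM1}.

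We show that unitarity can be transferred to finite dimensional modules in the archimedean case as well, as a necessary condition. The algebra which acts is the finite $W$-algebra, a quantization of the centralizer of $e$. We then use this to prove exhaustion results which include the exceptional groups.

\subsection{}\label{sec:1.2}
Let $G$ be a connected semisimple Lie group with finite center, not necessarily linear. Write $\fg_0$ for its Lie algebra, $\fg$ for the complexification, and $U=U(\fg)$. Let $(\pi,\CH)$ be an irreducible unitary representation, and $J\subset U$ the annihilator of the smooth vectors $\CH^\infty$. The associated variety of $J$ is the closure of a nilpotent orbit $\CO\subset\fg^*$. The wave front set $\WF(\pi)\subset i\fg_0^*$ of \cite{Ho} meets $\CO$ (\cite{BV}, \cite{Ro}).

A point $\xi\in\CO$ determines a Lie triple $\{e,h,f\}$ up to conjugacy, and a finite $W$-algebra $W$ (\cite{P1}). Losev \cite{L1} attaches to $J$ an ideal $J_\dagger\subset W$ of finite codimension. The irreducible modules of $W/J_\dagger$ form one orbit under the component group $A(\CO)$, and any one of them determines $J$. We call them the \emph{$W$-modules of $\pi$}. The ideal $J$ is \emph{multiplicity free} if $W/J_\dagger=\bC$.

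The \emph{unipotent ideal} $I(\CO)$ is the kernel of the map from $U$ to the canonical quantization of $\bC[\CO]$ (\cite{LMM}). It is multiplicity free. An orbit is \emph{rigid} if it is not induced from a proper Levi subalgebra.

\begin{definition}
Let $Exc$ be the following set of six rigid orbits:
\[
Exc=\{\underbrace{\wti A_1}_{G_2},\ \underbrace{\wti A_2+A_1}_{F_4},\ \underbrace{(A_3+A_1)'}_{E_7},\ \underbrace{A_3+A_1,\ A_5+A_1,\ D_5(a_1)+A_2}_{E_8}\}.
\]
\end{definition}

\subsection{}\label{t:A}
When $\xi\in i\fg_0^*$, the triple can be taken in $\fg_0$, and $W$ inherits a $*$ operation from $U$ (section \ref{sec:2.3}). A $W$-module is \emph{unitary} if it has a positive definite hermitian form for which $*$ is the adjoint.

\begin{theorem}
Let $\pi$ be an irreducible unitary representation of $G$, and let $\xi\in\WF(\pi)\cap\CO$. Then at least one of the $W$-modules of $\pi$ is unitary.
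\end{theorem}

\begin{corollary}
Assume in addition that $\fg$ is simple, that $\CO$ is rigid, and that the centralizer of $\{e,h,f\}$ in $\fg_0$ has no compact simple factor. Then $J$ is multiplicity free. If $\CO\notin Exc$, then $J=I(\CO)$.
\end{corollary}

\subsection{}\label{t:B}
Suppose now that $G$ is a complex group. Then $\fg=\fg^+\oplus\fg^-$ is the sum of a holomorphic and an antiholomorphic copy of the Lie algebra. Set $J^+=J\cap U(\fg^+)$, and let $\CO^+$ be its orbit.

\begin{theorem}
The $W$-modules of an irreducible unitary representation of a complex semisimple group are one dimensional. In particular, $J^+$ is multiplicity free whenever $A(\CO^+)$ acts trivially on $\fg^+_e/[\fg^+_e,\fg^+_e]$.
\end{theorem}

This refines the theorem of Vogan quoted in section \ref{sec:1.1}, because the Goldie rank of a primitive ideal divides the dimension of its $W$-modules (\cite{P2}).

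\subsection{}\label{t:C}
The orbit $\CO^+$ is birationally induced from a birationally rigid orbit $\CO_\fl$ of a Levi subalgebra $\fl\subset\fg^+$, and the pair $(\fl,\CO_\fl)$ is unique up to conjugacy (\cite{L3}). Let $\gamma(\CO_\fl)$ be the infinitesimal character of $I(\CO_\fl)$.

\begin{theorem}
Let $\pi$ be an irreducible unitary representation of a complex simple group. Assume that $J^+$ is multiplicity free, and that $\CO^+$ is not the orbit $D_7(a_1)$ in $E_8$. Then $J^+$ is the kernel of the map from $U(\fg^+)$ to a filtered quantization of $\bC[\CO^+]$. Hence $J^+$ is parabolically induced from the twist of $I(\CO_\fl)$ by a character $\nu$ of $\fl$, and its infinitesimal character is $\gamma(\CO_\fl)+\nu$.
\end{theorem}

This is the counterpart for complex groups of the decomposition $h/2+\nu$. For rigid orbits it gives a complete classification. Following \cite{LMM}, an irreducible admissible representation is a \emph{unipotent representation attached to $\CO^+$} if its annihilators in $U(\fg^+)$ and $U(\fg^-)$ are the unipotent ideals of $\CO^+$ and of the conjugate orbit.

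\begin{corollary}
An irreducible admissible representation of a complex simple group, whose orbit $\CO^+$ is rigid, is unitary if and only if it is a unipotent representation attached to $\CO^+$.
\end{corollary}

The ``if'' part is the theorem of \cite{DM2}. For $\CO^+\in Exc$ there is a second multiplicity free primitive ideal besides $I(\CO^+)$ (\cite{P3}). So the converse does not follow from theorem \ref{t:B}, and unitarity has to be used a second time.

\subsection{}\label{sec:1.6}
These results fall short of Vogan's conjecture, even for complex groups. They describe annihilators, and they say nothing about the range of $\nu$. Moreover, if $J^+$ is not multiplicity free, or if $\CO^+=D_7(a_1)$, we prove only theorem \ref{t:B}. For classical $\fg^+$ the one dimensional $W$-modules are classified in \cite{To}, and the multiplicity free ideals of almost all induced orbits are described in \cite{PT}. The new cases of theorem \ref{t:C} are in the exceptional groups.

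\subsection{}\label{sec:1.7}
The method is semiclassical. We consider sequences of smooth vectors which are concentrated near $t\xi$, as $t\to\infty$. They are a version of the microlocalized vectors of Nelson and Venkatesh \cite{NV}. Losev's completion of $U$ at $\xi$ acts on such sequences, and therefore so does $W$. The positivity of the inner product of $\CH$ then gives theorem \ref{t:A}. For complex groups we add the observation, which is the basis of the argument in \cite{V1}, that holomorphic operators commute with their adjoints.

For theorem \ref{t:C} we apply the same construction at a boundary point of $\CO$. There $W/J_\dagger$ is infinite dimensional, and positivity alone is not enough. We use the spectral theorem in $\CH$ to produce a vector of lowest energy, and apply lowering operators to it.

\subsection{}\label{sec:1.8}
The paper is organized as follows. Section \ref{sec:2} recalls what we need about $W$-algebras and defines the $*$ operation. Section \ref{sec:3} contains the analysis. Theorems \ref{t:A} and \ref{t:B} are proved in section \ref{sec:4}, and theorem \ref{t:C} in section \ref{sec:5}. The orbits of exceptional type covered by corollary \ref{t:C} are listed in section \ref{sec:6}.

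\smallskip
\noindent{\bf Notation.} The bar denotes conjugation of $\fg$ with respect to $\fg_0$, and $x^*=-\ovl x$. Thus $\pi(x^*)$ is the formal adjoint of $\pi(x)$. We write $(a_1,\dots,a_r)$ for the two sided ideal generated by the $a_i$.

\section{Finite $W$-algebras}\label{sec:2}

\subsection{}\label{sec:2.1}
Fix a nilpotent $\xi\in i\fg_0^*$. Write $\xi=i\kappa(e,\cdot)$, where $\kappa$ is the Killing form, and embed $e$ in a Lie triple $\{e,h,f\}\subset\fg_0$. Let $\fg(j)$ be the eigenspaces of $\ad h$. Let $Z$ be the centralizer of the triple in the adjoint group of $\fg$, and $\fz$ its Lie algebra. Then $\fg=V\oplus\fg_e$ with $V=[f,\fg]$, and the form $\omega(x,y)=\xi([x,y])$ is symplectic on $V$. Denote by $S\subset\fg^*$ the Slodowy slice at $\xi$.

Set
\begin{equation}
U_\hbar=T(\fg)[\hbar]/(xy-yx-\hbar^2[x,y]).
\end{equation}
It embeds in $U[\hbar]$ by $x\mapsto\hbar^2x$, and $U_\hbar/(\hbar)=\bC[\fg^*]$. For an ideal $J\subset U$, set $J_\hbar=U_\hbar\cap J[\hbar]$. The \emph{Kazhdan grading} gives $\fg(j)$ degree $j+2$ and $\hbar$ degree $1$. Extend $*$ to a conjugate linear anti-involution of $U_\hbar$ with $\hbar^*=\hbar$.

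Let $\fm$ be the ideal generated by $\hbar$ and the elements $x-\xi(x)$. It is homogeneous, and stable under $Z$ and $*$. So $Z\times\bC^\times$ and $*$ act on the completion $\wht U=\varprojlim U_\hbar/\fm^k$. We write $\fm$ for the maximal ideal of $\wht U$ too.

\subsection{}\label{sec:2.2}
Except for the condition on $*$, the next lemma is due to Losev (\cite{L1}, \cite{L2}).

\begin{lemma}
There is a $Z\times\bC^\times$-equivariant linear map $\iota:V\to\wht U$ such that
\[
\iota(x)\equiv x-\xi(x)\bmod\fm^2,\qquad [\iota(x),\iota(y)]=\hbar^2\omega(x,y),\qquad \iota(x^*)=\iota(x)^*.
\]
\end{lemma}

\begin{proof}
Write $\{a,b\}=\hbar^{-2}[a,b]$. This bracket lowers the $\fm$-adic order by at most two. Symmetrization in the elements $x-\xi(x)$ identifies $\bigoplus\fm^k/\fm^{k+1}$ with $S(V)\otimes S(\fg_e)[\hbar]$. The operators $\{x,\cdot\}$, $x\in V$, become the partial derivatives in the first factor.

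Start with $\iota(x)=x-\xi(x)$. Suppose that $\iota$ is equivariant, commutes with $*$, and that
\[
r(x,y):=\{\iota(x),\iota(y)\}-\omega(x,y)\in\fm^k,\qquad k\ge1.
\]
By the Jacobi identity, $r$ modulo $\fm^{k+1}$ is a closed polynomial $2$-form. By the Poincar\'e lemma there is a linear $b:V\to\fm^{k+1}$ with
\begin{equation}\label{eq:b}
r(x,y)\equiv\{x,b(y)\}+\{b(x),y\}\mod\fm^{k+1}.
\end{equation}
The group $Z\times\bC^\times$ is reductive, so we may take $b$ equivariant. We have $\{a,a'\}^*=-\{a^*,a'^*\}$ and $r(x,y)^*=-r(x^*,y^*)$. Therefore $x\mapsto b(x^*)^*$ is another equivariant solution of (\ref{eq:b}), and we replace $b$ by the average of the two. Now $\iota-b$ satisfies the assumption with $k+1$ in place of $k$. The process converges.
\end{proof}

\subsection{}\label{sec:2.3}
The facts in this section and the next are from \cite{P1}, \cite{L1} and \cite{L2}. Let $\wht\bA$ be the completed Weyl algebra generated by $\iota(V)$ and $\hbar$, and let $\wht W$ be its centralizer. Then
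\begin{equation}\label{eq:dec}
\wht U=\wht\bA\,\wht\otimes_{\bC[[\hbar]]}\,\wht W.
\end{equation}
The span $W_\hbar$ of the homogeneous elements of $\wht W$ is the Rees algebra of the finite $W$-algebra $W=W_\hbar/(\hbar-1)$. If $a\in W$ has degree at most $d$, we write $\hbar^da$ for its homogeneous lift of degree $d$. By lemma \ref{sec:2.2}, $*$ preserves $\wht W$ and its grading. This defines the $*$ operation on $W$.

We have $\gr W=\bC[S]\cong S(\fg_e)$. There is a $Z$-equivariant linear map $\Theta:\fg_e\to W$ whose image generates $W$, with the following properties.
\begin{enumerate}
\item If $x\in\fg_e\cap\fg(i)$ and $y\in\fg_e\cap\fg(j)$, then $\Theta(x)$ has degree $i+2$, and $[\Theta(x),\Theta(y)]-\Theta([x,y])$ is a polynomial in generators of degree less than $i+j+2$.
\item The restriction of $\Theta$ to $\fz$ is a Lie homomorphism, and $\ad\Theta(\fz)$ is the differential of the action of $Z$.
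\end{enumerate}
For $z\in\fz$, the element $\hbar^2\Theta(z)$ is the difference between $z$ and the symmetrized quadratic element of $\wht\bA$ which acts on $\iota(V)$ as $z$ does. Consequently
\begin{equation}\label{eq:zstar}
\Theta(z^*)=\Theta(z)^*,\qquad z\in\fz.
\end{equation}

\subsection{}\label{sec:2.4}
Completion at $\xi$ and (\ref{eq:dec}) define an exact tensor functor $M\mapsto M_\dagger$ from Harish-Chandra $U$-bimodules to $Z$-equivariant $W$-bimodules. Let $\CO_\xi$ be the complex orbit of $\xi$.
\begin{enumerate}
\item A good filtration of $M$ induces a filtration of $M_\dagger$, and $\gr M_\dagger$ is the restriction of $\gr M$ to $S$. For an ideal $J$, the closure of $J_\hbar$ in $\wht U$ is the closed ideal generated by the Rees ideal of $J_\dagger$.
\item The functor takes bimodules supported on $\ovl{\CO_\xi}$ to finite dimensional ones. A finite dimensional equivariant bimodule $N$ determines a Harish-Chandra bimodule $N^\dagger$, supported on $\ovl{\CO_\xi}$, with $\Hom(M,N^\dagger)=\Hom(M_\dagger,N)$ for all $M$. If $M$ is supported on $\ovl{\CO_\xi}$, the kernel and cokernel of $M\to(M_\dagger)^\dagger$ are supported on the boundary.
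\item If $J$ is primitive with orbit $\CO_\xi$, then $W/J_\dagger$ is semisimple. Its irreducible modules form one orbit under $Z/Z^0$, and each of them determines $J$.
\end{enumerate}

\subsection{}\label{sec:2.5}
If $G$ is complex, $*$ interchanges $\fg^+$ and $\fg^-$. We construct $\iota$ on $V\cap\fg^+$, with values in the completion for $\fg^+$, and extend it by $*$. Then
\begin{equation}
W=W^+\otimes W^-,\qquad W^-=(W^+)^*,\qquad W/J_\dagger=W^+/J^+_\dagger\otimes W^-/(J^+_\dagger)^*.
\end{equation}

\section{Wave packets}\label{sec:3}

In this section $\pi$, $J$ and $\CO$ are as in section \ref{sec:1.2}, and $\xi\in i\fg_0^*$ is nilpotent.

\subsection{}\label{sec:3.1}
Fix a sequence of positive numbers $\hbar_n\to0$. The algebra $U_\hbar$ acts on sequences $v=(v_n)$ in $\CH^\infty$ by
\[
(\hbar v)_n=\hbar_nv_n,\qquad (xv)_n=\hbar_n^2\,\pi(x)v_n.
\]
The element $a^*$ acts by the adjoint of $a$, and $J_\hbar$ acts by zero. We usually omit the index $n$. A sequence of numbers or vectors is \emph{negligible} if it is $O(\hbar^N)$ for every $N$. Let $\CR$ be the ring of numerical sequences which are $O(\hbar^{-N})$ for some $N$.

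\begin{definition}
The sequence $v$ is a \emph{wave packet at $\xi$} if there are $\delta>0$ and $N$ such that
\[
\|av\|=O(\hbar^{k\delta-N})\qquad\text{for all }k\ge0,\ a\in\fm^k\subset U_\hbar.
\]
We denote by $\CE$ the space of wave packets modulo the negligible ones.
\end{definition}

Since $\|av\|^2\le\|a^*av\|\,\|v\|$, the negligible wave packets form a submodule. So $\CE$ is a module over $\CR\otimes U_\hbar$.

\subsection{}\label{sec:3.2}
\begin{lemma}
The action of $U_\hbar$ on $\CE$ extends to $\wht U$, and induces an action of $W/J_\dagger$. For $a$ in either algebra and $u,v\in\CE$, the sequence $\langle au,v\rangle-\langle u,a^*v\rangle$ is negligible.
\end{lemma}

\begin{proof}
This is Borel summation. Let $a\in\wht U$, and choose $a_k\in U_\hbar$ congruent to $a$ modulo $\fm^k$. For $K\ge k$ and $b\in\fm^j$, we have
\[
\|b(a_K-a_k)v\|\le\hbar^{(j+k)\delta-N-1}
\]
as soon as $n$ is large. It is enough to consider countably many $b$. Hence if $K(n)\to\infty$ slowly enough, $w_n=(a_{K(n)}v)_n$ satisfies
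\[
\|b(w-a_kv)\|=O(\hbar^{(j+k)\delta-N-1})\qquad\text{for all }j,k\text{ and }b\in\fm^j.
\]
Thus $w$ is a wave packet, and these estimates determine its class $av\in\CE$. The module axioms and the adjoint relation hold for the $a_k$, and pass to the limit. For the same reason, the closure of $J_\hbar$ acts by zero.

Since $\hbar$ is invertible on $\CE$, an element $a\in W$ of degree at most $d$ acts by $\hbar^{-d}(\hbar^da)$. By section \ref{sec:2.4}(1), $J_\dagger$ acts by zero.
\end{proof}

\subsection{}\label{sec:3.3}
Recall that $\WF(\pi)$ is the closure of the union of the wave front sets, at the identity, of the functions $\operatorname{tr}(T\pi(g))$ with $T$ of trace class.

\begin{proposition}
Assume that $\xi$ lies in the closure of a $G$-orbit in $\WF(\pi)\cap\CO$. Then for a suitable sequence $\hbar_n$ and some $N$, there is a wave packet $w$ at $\xi$ with $\|w\|\ge\hbar^N$.
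\end{proposition}

\begin{proof}
The case $\CO=0$ is trivial. In the first two steps we assume that $\xi\in\WF(\pi)\cap\CO$.

\smallskip
\noindent{\bf Step 1.} {\it There are points $\zeta=\zeta_n\in i\fg_0^*$ in any given neighborhood of $\xi$, and vectors $v=v_n$ with $\|v\|\ge\hbar^N$, such that for all $k$ and all $x_i\in\fg$}
\begin{equation}\label{eq:moving}
\|(x_1-\zeta(x_1))\dotsb(x_k-\zeta(x_k))\,v\|=O(\hbar^k).
\end{equation}

For $\eta\in i\fg_0^*$ and $\psi\in C_c^\infty(\fg_0)$, set
\[
P(\psi)=\int\psi(X)\,e^{-\eta(X)/\hbar^2}\,\pi(\exp X)\,dX.
\]
By the definition of $\WF(\pi)$, there are $\varphi$ with support arbitrarily close to $0$, points $\eta_n$ arbitrarily close to $\xi$, and $\hbar_n\to0$, such that $\|P(\varphi)\|$ is at least a fixed power of $\hbar$. Cut $\varphi$ into $O(\hbar^{-\dim\fg_0})$ pieces by a partition of unity. Each piece $\psi$ satisfies
\begin{equation}\label{eq:psi}
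\operatorname{supp}\psi\subset\{|X-X_0|\le\hbar\},\qquad\partial^\alpha\psi=O(\hbar^{-|\alpha|}),
\end{equation}
for some $X_0$. For one of them, $\|P(\psi)\|$ is still at least a fixed power of $\hbar$.

Let $R_x$ be the right invariant vector field of $x$ in exponential coordinates, and put $\zeta(x)=\eta(R_x(X_0))$. Integration by parts gives $(\hbar^2\pi(x)-\zeta(x))P(\psi)=\hbar P(\psi')$, where
\[
\psi'=\hbar^{-1}\eta\big(R_x(X)-R_x(X_0)\big)\,\psi-\hbar\operatorname{div}(\psi R_x).
\]
The function $\psi'$ satisfies (\ref{eq:psi}) again. So we can take $v=P(\psi)u$, with a suitable unit vector $u$.

\smallskip
\noindent{\bf Step 2.} {\it We can replace $\zeta$ by $\xi$.}

Let $a\in J_\hbar$ have image $p\in\bC[\fg^*]$. Then $a-p(\zeta)$ is a polynomial in $\hbar$ and the $x-\zeta(x)$, with bounded coefficients and no constant term. Since $a$ acts by zero, (\ref{eq:moving}) gives $|p(\zeta)|^k\|v\|=O(\hbar^k)$ for every $k$. Hence $p(\zeta)=O(\hbar^{1/2})$.

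These polynomials $p$ define the set $\ovl\CO$. By the \L ojasiewicz inequality, the distance from $\zeta$ to $\ovl\CO\cap i\fg_0^*$ is $O(\hbar^\delta)$ for some $0<\delta\le1$. Near $\xi$, this set coincides with $G\cdot\xi$. So there are $g_n$ in a compact subset of $G$ with $g\cdot\zeta-\xi=O(\hbar^\delta)$, and $w=\pi(g)v$ is the required wave packet.

\smallskip
\noindent{\bf Step 3.} {\it Passage to a point $\xi'$ in the closure of $G\cdot\xi$.}

The group $\Ad(G)$ is semialgebraic, and a semialgebraic function of one variable grows at most polynomially. Hence there is $C$ such that for all large $r$ we can find $g\in G$ with $|g\cdot\xi-\xi'|\le1/r$ and $\|\Ad g^{-1}\|\le r^C$. Take $r=\hbar^{-\epsilon}$, with $0<\epsilon\le1$ and $C\epsilon<\delta$. If $x'=\Ad(g^{-1})x$, then
\[
\pi(g)^{-1}(x-\xi'(x))\pi(g)=(x'-\xi(x'))+(g\cdot\xi-\xi')(x).
\]
A product of $k$ such factors takes $w$ to a vector of norm $O((\hbar^{\delta-C\epsilon}+\hbar^\epsilon)^k)$. Thus $\pi(g)w$ is a wave packet at $\xi'$.
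\end{proof}

\subsection{}\label{sec:3.4}
The rest of section \ref{sec:3} is needed only for theorem \ref{t:C}. Let $v$ be a sequence of unit vectors such that $\|av\|=O(1)$ for all $a\in U_\hbar$. We say that a $*$-stable ideal $\fa\subset U_\hbar$ has \emph{rate} $\gamma\in(0,1]$ if $\|av\|=O(\hbar^{k\gamma})$ for all $k$ and all $a\in\fa^k$.

\begin{lemma}
\begin{enumerate}
\item If $\fa^p$ has rate $\gamma$, then $\fa$ has rate $\gamma/p$.
\item Let $H=c_1^2+\dots+c_r^2$, with $c_j^*=c_j$. If $(H,\hbar)$ has rate $\gamma$, then $\fc=(c_1,\dots,c_r,\hbar)$ has rate $\gamma/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\|av\|^{2p}\le\langle(a^*a)^pv,v\rangle$.

For (2) we use induction on $k$. Modulo $\hbar\fc^{k-1}$, the ideal $\fc^k$ is spanned by the elements $ac_I$, where $c_I$ is a product of $k$ of the $c_j$. Every commutator in $U_\hbar$ is divisible by $\hbar^2$, and therefore
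\[
\sum_I(ac_I)^*(ac_I)-a^*aH^k\in\hbar^2\,\fc^{k-1}\fc^{k-1}.
\]
Apply this to $v$ and pair with $v$. By the induction hypothesis,
\[
\sum_I\|ac_Iv\|^2=O(\hbar^{k\gamma})+O(\hbar^{2+(k-1)\gamma})=O(\hbar^{k\gamma}).\qedhere
\]
\end{proof}

\subsection{}\label{sec:3.5}
\begin{proposition}
Let $\xi$ and $\hbar_n$ be as in proposition \ref{sec:3.3}. Let $\theta_1,\dots,\theta_r\in W$ be self-adjoint elements of degree $d>0$, whose symbols have no common zero on $S\cap\ovl\CO$ other than $\xi$. Set $\Lambda=\sum\theta_j^2$. Then there are a wave packet $v$ of unit vectors, and a real sequence $\ep\in\CR$, such that
\begin{enumerate}
\item $\Lambda v=\ep v$ in $\CE$;
\item for every $u\in\CR Wv$, we have $\langle(\Lambda-\ep)u,u\rangle\ge0$ up to a negligible error.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a basis $x_1,\dots,x_{2m}$ of $V$, with $x_i^*=x_i$, so that the elements $\hbar^{-1}\iota(x_i)$ satisfy the canonical commutation relations. The sum $Q$ of their squares is a harmonic oscillator which commutes with $W$. Let $b_j$ run through the elements $\iota(x_i)$ and $\hbar^d\theta_i$, and put
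\[
\wht H=\sum b_j^2=\hbar^2Q+\hbar^{2d}\Lambda\in\wht U.
\]
By (\ref{eq:dec}), section \ref{sec:2.4}(1), and the assumption on the symbols, there is $p$ such that $\fm^p$ lies in the closed ideal of $\wht U$ generated by the $b_j$, $\hbar$ and $J_\hbar$.

Let $y_i=x'_i-\xi(x'_i)$, where $x_i'$ runs through a self-adjoint basis of $\fg$, and put $\Delta=\sum y_i^2$. For $K>p$, let $b_{j,K}\in U_\hbar$ be a self-adjoint polynomial of degree less than $K$ in the $y_i$ and $\hbar$, congruent to $b_j$ modulo $\fm^K$. Set
\[
H_K=\sum b_{j,K}^2+\Delta^{2K}\equiv\wht H\mod\fm^K.
\]

\smallskip
\noindent{\bf Step 1.} {\it The lowest eigenvector of $H_K$, for fixed $K$.}

For each $n$, $H_K$ acts by a nonnegative elliptic element of $U$. It is essentially self-adjoint on $\CH^\infty$ (\cite{NS}). Its resolvent is compact because $\pi$ is irreducible, and its eigenvectors are smooth. Let $E$ be the lowest eigenvalue, and $v$ a unit eigenvector.

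Let $w$ be the wave packet of proposition \ref{sec:3.3}. We have $E^k\|w\|^2\le\langle H_K^kw,w\rangle$ for all $k$, and $H_K\in\fm$. Therefore $E=O(\hbar^\delta)$, for some $\delta\in(0,1]$ which does not depend on $K$.

If $a\in U_\hbar$ has degree at most $2l$ in the $y_i$, then $\|au\|\le C\|(1+\Delta)^lu\|$ for all $u\in\CH^\infty$. This is Nelson's inequality (\cite{Ne}, section 6). It is uniform in $n$, because the structure constants of the $y_i$ are bounded. The eigenvalue equation gives $\|\Delta^{l+2K}v\|\le C\|(1+\Delta)^{l+K}v\|$ for each $l$. By interpolation these norms are bounded. Thus $\|av\|=O(1)$ for all $a\in U_\hbar$.

\smallskip
\noindent{\bf Step 2.} {\it The ideal $\fm$ has rate $\gamma=\delta/2p$ on $v$.}

Since $(H_K,\hbar)^k=\sum_i\hbar^iU_\hbar H_K^{k-i}$, the ideal $(H_K,\hbar)$ has rate $\delta$. By lemma \ref{sec:3.4}(2), the ideal $\fc$ generated by the $b_{j,K}$, $\Delta^K$ and $\hbar$ has rate $\delta/2$. By part (1) of the lemma $(\Delta,\hbar)$ has a positive rate, and by part (2) so does $\fm$.

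This last rate depends on $K$, and we improve it. By the choice of $p$, we have $\fm^p\subset\fc+J_\hbar+\fm^{p+1}$. Iterating,
\[
\fm^{pk}\subset\fc^k+J_\hbar+\fm^L\qquad\text{for all }k\text{ and }L.
\]
Taking $L$ large, we see that $\fm^p$ has rate $\delta/2$. The claim follows from lemma \ref{sec:3.4}(1).

\smallskip
\noindent{\bf Step 3.} {\it The limit $K\to\infty$.}

For $k\le K$ we have $H_K-H_k\in\fm^k$. Since $\gamma$ does not depend on $K$, we can let $K=K(n)$ tend to infinity so slowly that
\[
\|bv\|=O(\hbar^{k\gamma-1}),\qquad\|(H_K-H_k)av\|=O(\hbar^{k\gamma-1})
\]
for all $k>p$, $b\in\fm^k$ and $a\in U_\hbar$. Then $v$ is a wave packet. For each $n$, the operator $H_K-E$ is nonnegative and kills $v$. Hence $\wht Hv=Ev$ in $\CE$, and $\langle(\wht H-E)u,u\rangle\ge0$ up to a negligible error, for all $u\in\CR\wht Uv$.

An annihilation operator $a$ of $Q$ satisfies $[\wht H,a]=-2\hbar^2a$. The inequality for $u=av$ gives $av=0$. So $Q$ acts on $\CR Wv$ by the scalar $m$, and the proposition holds with $\ep=\hbar^{-2d}(E-m\hbar^2)$.
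\end{proof}

\section{Unitarity of the $W$-modules}\label{sec:4}

\subsection{}\label{sec:4.1}
\begin{proof}[Proof of theorem \ref{t:A}]
By proposition \ref{sec:3.3}, $\CE\ne0$. By lemma \ref{sec:3.2}, the image $D$ of $W$ in the endomorphisms of $\CE$ is a nonzero quotient of the finite dimensional algebra $W/J_\dagger$.

Up to a negligible error, $\|av\|^2=\langle a^*av,v\rangle$. So if $a^*a$ kills $\CE$, then so does $a$. Applying this to $a^*$, we see that the kernel of $W\to D$ is $*$-stable. Thus $D$ is a $*$-algebra in which
\begin{equation}\label{eq:proper}
a^*a=0\ \Longrightarrow\ a=0.
\end{equation}

By section \ref{sec:2.4}(3), $D$ is a product of matrix algebras. By (\ref{eq:proper}), $*$ preserves each factor. On a factor $\operatorname{End}(M)$, it is the adjoint for a nondegenerate hermitian form on $M$. If this form had an isotropic line, an operator with that line as its image would contradict (\ref{eq:proper}). So the form is definite.
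\end{proof}

\subsection{}\label{sec:4.2}
\begin{proof}[Proof of theorem \ref{t:B}]
Let $M=M^+\otimes M^-$ be a unitary $W$-module of $\pi$. If $a\in W^+$, then $a^*\in W^-$ commutes with $a$. So every element of $\operatorname{End}(M^+)$ acts on $M$ by a normal operator. A normal nilpotent operator is zero, and therefore $\dim M^+=1$. Similarly $\dim M^-=1$. The other $W$-modules of $\pi$ are conjugate to $M$.

By section \ref{sec:2.3}(1), a character of $W^+$ is determined by its values on the image under $\Theta$ of a $Z$-stable complement to $[\fg^+_e,\fg^+_e]$. The group $Z^0$ acts trivially on such a complement. If $A(\CO^+)$ does too, then $M^+$ is fixed by $Z$, and $W^+/J^+_\dagger=\bC$ by section \ref{sec:2.4}(3).
\end{proof}

\subsection{}\label{sec:4.3}
For a rigid orbit in a simple Lie algebra, Yakimova \cite{Ya} and de Graaf \cite{dG} showed that
\begin{equation}\label{eq:perfect}
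\fg_e=[\fg_e,\fg_e]\quad\text{if }\CO\notin Exc,\qquad\fg_e=[\fg_e,\fg_e]\oplus\bC e\quad\text{if }\CO\in Exc.
\end{equation}
In particular $\fz$ is semisimple, and $Z$ acts trivially on $\fg_e/[\fg_e,\fg_e]$.

\begin{proof}[Proof of corollary \ref{t:A}]
Let $M$ be a unitary $W$-module of $\pi$. By (\ref{eq:zstar}), it is a finite dimensional unitary representation of $\fz\cap\fg_0$. This algebra is semisimple without compact factors, so $\Theta(\fz)$ acts by zero.

Let $W_1$ be the quotient of $W$ by the ideal generated by $\Theta(\fz)$. By section \ref{sec:2.3}(2), $\Theta([\fz,\fg_e])$ vanishes in $W_1$. If $x,y\in\fg_e$ have positive $h$-weights, then $\Theta([x,y])$ is a polynomial in generators of smaller degree, by section \ref{sec:2.3}(1). Using (\ref{eq:perfect}) and induction on the degree, we find that $W_1$ is generated by the $Z$-invariant element $\Theta(e)$. So $M$ is one dimensional and fixed by $Z$, and $J$ is multiplicity free.

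If $\CO\notin Exc$, the same induction gives $W_1=\bC$. The one dimensional module attached to $I(\CO)$ also factors through $W_1$. Hence it is equal to $M$, and $J=I(\CO)$.
\end{proof}

\section{Slices of dimension two}\label{sec:5}

In this section we prove theorem \ref{t:C}. Except in section \ref{sec:5.4}, all objects refer to the factor $\fg^+$, and we drop the superscript.

\subsection{}\label{sec:5.1}
By assumption, $(U/J)_\dagger=\bC$ at a point of $\CO$. Set $\CA=((U/J)_\dagger)^\dagger$. By its construction (\cite{L1}, section 3), $\CA$ is the algebra of sections over $\CO$ of the microlocalization of $U/J$. It contains $U/J$, and it has a good algebra filtration with
\begin{equation}
\gr\CA\subset\bC[\CO].
\end{equation}
We must show that this is an equality. Section \ref{sec:2.4}(2) gives the following maximality property.
\begin{itemize}
\item[(M)] Let $M\supset\CA$ be a Harish-Chandra bimodule. If $M/\CA$ is supported on the boundary of $\CO$, and no nonzero subbimodule of $M$ is, then $M=\CA$.
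\end{itemize}

\subsection{}\label{sec:5.2}
Let $\CO'\subset\ovl\CO$ be an orbit of codimension two. Through section \ref{sec:5.4}, we take $W$, $Z$, $S$ and $\dagger$ at a point $\xi'\in\CO'$. Let $\Sigma_1,\dots,\Sigma_l$ be the irreducible components of the surface $S\cap\ovl\CO$, and $\wti\Sigma_i$ their normalizations. The $\Sigma_i$ are smooth and disjoint away from $\xi'$, and $Z$ permutes them transitively.

Put $B=\CA_\dagger$. By section \ref{sec:2.4}(1), $\gr B$ is a subalgebra of $\bigoplus\bC[\wti\Sigma_i]$ which contains the image of $\bC[S]$. In particular it has finite codimension.

\begin{lemma}
There is a decomposition of filtered algebras $B=\bigoplus B_i$, such that $\bC[\Sigma_i]\subset\gr B_i\subset\bC[\wti\Sigma_i]$.
\end{lemma}

\begin{proof}
Let $B_i$ be the algebra of sections over $\Sigma_i\setminus\{\xi'\}$ of the microlocalization of $B$. It satisfies the two inclusions, and $B$ has finite codimension in $\wti B=\bigoplus B_i$. We show that $B=\wti B$.

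Let $I'\subset B$ be the right annihilator of $\wti B/B$. It is a $Z$-stable ideal of finite codimension. Let $I$ be the kernel of $\CA\to(B/I')^\dagger$. Then $\CA/I$ is supported on $\ovl{\CO'}$, and $I_\dagger\subset I'$.

Consider the bimodule $M$ of right $U$-linear maps $I\to\CA$. The bimodule $I$ has a presentation by bimodules $F\otimes U$, with $F$ finite dimensional, and these have duals. It follows that $M$ is a subbimodule of some $\CA\otimes F^*$, and that the exact tensor functor $\dagger$, at any point, commutes with the formation of $M$. Left multiplication embeds $\CA$ in $M$, and at a point of $\CO$ both go to $\bC$. So $M=\CA$ by (M).

At $\xi'$ this says that every right $W$-linear map $I_\dagger\to B$ is left multiplication by an element of $B$. Left multiplication by $b\in\wti B$ is such a map. Since $I_\dagger$ has finite codimension in $\wti B$, its left annihilator there is zero. Hence $b\in B$.
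\end{proof}

\subsection{}\label{sec:5.3}
The surfaces $\Sigma_i$ were determined in \cite{KP} for the classical types, and in \cite{FJLS} for the exceptional types. If $\CO$ is not $D_7(a_1)$ in $E_8$, then either $\Sigma_i$ is normal, or
\begin{equation}\label{eq:m}
\bC[\Sigma_i]=\bC\oplus(x,y)^2\ \subset\ \bC[x,y]=\bC[\wti\Sigma_i].
\end{equation}
The second case is called $m$ in \cite{FJLS}. In it, $x$ and $y$ have Kazhdan degree one, because the symplectic form has degree two.

Denote by $F_k$ the irreducible $\mathfrak{sl}(2)$-module of dimension $k+1$. We normalize infinitesimal characters so that $F_k$ has infinitesimal character $\pm(k+1)$.

\begin{lemma}
Assume that $\gr B\ne\bigoplus\bC[\wti\Sigma_i]$. Then $B=W/J_\dagger$, and there is a subalgebra $\fs\cong\mathfrak{sl}(2)$ of $\fz$ such that
\begin{enumerate}
\item the symbols of $\Theta(\fs)$ have no common zero on $S\cap\ovl\CO$ other than $\xi'$;
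\item the center of $U(\fs)$ maps to $B$ by the infinitesimal character $\pm3/2$;
\item the $F_3$-isotypic component $T$ of $B$, under $\ad\fs$, satisfies $BT=B$.
\end{enumerate}
\end{lemma}

\begin{proof}
By lemma \ref{sec:5.2} we are in the case (\ref{eq:m}). The functions of degree two on $S$ form the Lie algebra $\fz$, and they map onto $\langle x^2,xy,y^2\rangle\cong\mathfrak{sl}(2)$. So each $\Sigma_i$ singles out an ideal of $\fz$ of type $A_1$. Let $\fs$ be a diagonal subalgebra in the sum of these ideals. Then (1) is clear.

The $\fs$-module $\bC[\wti\Sigma_i]/\bC[\Sigma_i]=F_1$ is irreducible. Hence $\gr B_i=\bC[\Sigma_i]$ for some $i$, and by the action of $Z$, for all $i$. Under $\ad\fs$ we have
\[
B_i\cong F_0\oplus F_2\oplus F_3\oplus F_4\oplus\dotsb.
\]
The invariants are the scalars, so the center of $U(\fs)$ maps to $B_i$ by an infinitesimal character $\pm\lambda$. The odd summands form a Harish-Chandra $U(\fs)$-bimodule with lowest type $F_3$, and with infinitesimal character $\pm\lambda$ on both sides. An irreducible bimodule with lowest type $F_k$ has infinitesimal characters $\pm\lambda_1,\pm\lambda_2$ with $\lambda_1-\lambda_2=k$. Therefore $2\lambda=\pm3$, which is (2).

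No nonzero finite dimensional $\fs$-module has this infinitesimal character. Both $B/(W/J_\dagger)$ and $B/BT$ are finite dimensional left $\fs$-modules; for the second, note that the cubics generate an ideal of finite codimension in (\ref{eq:m}). So both are zero.
\end{proof}

\subsection{}\label{sec:5.4}
\begin{proposition}
If $\pi$ is unitary, then $\gr B=\bigoplus\bC[\wti\Sigma_i]$.
\end{proposition}

\begin{proof}
Suppose not, and let $\fs$ be as in lemma \ref{sec:5.3}. We now use both factors $\fg^\pm$, so that $W/J_\dagger=B\otimes B^*$. Restriction to $\fg^+$ identifies $i\fg_0^*$ with $(\fg^+)^*$, and $\CO^+$ is a single $G$-orbit. Hence proposition \ref{sec:3.3} applies at $\xi'$.

Choose a basis $A_1,A_2,A_3$ of $\Theta(\fs)$ with $[A_1,A_2]=iA_3$ and cyclically. Put $L_j=A_j+A_j^*$ and $P_j=-i(A_j-A_j^*)$. These are self-adjoint, and they satisfy the relations of rotations and boosts:
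\[
[L_1,L_2]=iL_3,\qquad[L_1,P_2]=iP_3,\qquad[P_1,P_2]=-iL_3,\quad\text{etc.}
\]
We use vector notation. Lemma \ref{sec:5.3}(2) says that $4A^2=(3/2)^2-1$. Therefore
\begin{equation}\label{eq:cas}
P\cdot L=0,\qquad P^2=L^2-\tfrac54.
\end{equation}
Set $R=i\,P\times L$. The commutation relations and (\ref{eq:cas}) give
\[
[L^2,P]=2P+2R,\qquad[L^2,R]=2PL^2,\qquad P\cdot R=L^2.
\]
These yield the classical lowering operators for the Lorentz group. Suppose that $u\in\CE$ satisfies $L^2u=j(j+1)u$, where $j\in\CR$ is real, and put $u_k=(jP_k-R_k)u$. Then, up to negligible errors,
\begin{equation}\label{eq:lower}
L^2u_k=j(j-1)u_k,\qquad\sum_{k=1}^3\langle u_k,P_ku\rangle=j\big(j^2-\tfrac94\big)\|u\|^2.
\end{equation}

By lemma \ref{sec:5.3}(1), proposition \ref{sec:3.5} applies to $\Lambda=L^2+P^2=2L^2-\frac54$. It gives a wave packet $v$ of unit vectors, which is an eigenvector of $L^2$ with the lowest eigenvalue possible on $\CR Wv$. Since $P^2\ge0$, this eigenvalue is at least $\frac54$ up to a negligible error. So we can write it as $\ell(\ell+1)$ with $\ell\ge\frac12$.

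Apply (\ref{eq:lower}) to $v$. The eigenvalue on the $v_k$ is smaller by $2\ell$, so $v_k=0$ in $\CE$. The second equation shows that $\ell-\frac32$ is negligible. Thus $L^2v=\frac{15}4v$, and $L^2\ge\frac{15}4$ on $Wv$.

In particular $Wv$ contains no nonzero eigenvector with $j=0$ or $j=1$. By (\ref{eq:lower}), it contains none with $j=2$, and then none with $j=3$.

Let $Y$ be the module generated by $v$ under the $L_k$. It has the infinitesimal character of $F_3$, and $TY$ is a quotient of a sum of copies of $F_3\otimes Y$. By Kostant's theorem \cite{Ko}, $TY$ is killed by
\[
\prod_{j=0}^3\big(L^2-j(j+1)\big).
\]
So $TY=0$. Now lemma \ref{sec:5.3}(3) gives $v\in BTv=0$, a contradiction.
\end{proof}

\subsection{}\label{sec:5.5}
The last step is the usual extension across a subset of codimension four, as in \cite{L3}.

\begin{proof}[Proof of theorem \ref{t:C}]
Let $X=\operatorname{Spec}\bC[\CO]$. Let $X^0\subset X$ be the preimage of the union of $\CO$ and the orbits of codimension two in $\ovl\CO$. The variety $X$ has rational singularities (\cite{Pa}), so it is Cohen--Macaulay. The complement of $X^0$ has codimension at least four. Therefore the structure sheaf of $X^0$ has no first cohomology.

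By proposition \ref{sec:5.4}, $\bC[\CO]/\gr\CA$ is supported outside $X^0$. So the microlocalization of $\CA$ is a filtered quantization of the structure sheaf of $X^0$. Because of the vanishing of $H^1$, its algebra $\CA'$ of global sections satisfies $\gr\CA'=\bC[\CO]$. It is a Harish-Chandra bimodule containing $\CA$, and $\CA'=\CA$ by (M).

Thus $\CA$ is a filtered quantization of $\bC[\CO]$, and $J$ is the kernel of $U\to\CA$. Every filtered quantization of $\bC[\CO]$ is parabolically induced from the canonical quantization of $\bC[\CO_\fl]$, twisted by a character $\nu$ of $\fl$. Its kernel is the induced ideal, and has infinitesimal character $\gamma(\CO_\fl)+\nu$. For these two facts see \cite{L3}, and \cite{LMM}, chapters 4 and 8.
\end{proof}

\begin{proof}[Proof of corollary \ref{t:C}]
Let $\pi$ be unitary, with $\CO^+$ rigid. By (\ref{eq:perfect}) and theorem \ref{t:B}, $J^+$ is multiplicity free. The orbit $D_7(a_1)$ is not rigid, so theorem \ref{t:C} applies, with $\fl=\fg^+$ and $\nu=0$. Hence $J^+=I(\CO^+)$. The same argument applies to $\fg^-$. Conversely, unipotent representations of complex groups are unitary by \cite{DM2}.
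\end{proof}

\section{Table of rigid orbits}\label{sec:6}

For reference we list the nonzero rigid orbits of the exceptional Lie algebras, in the Bala--Carter notation (see \cite{P3}). For each of them, corollary \ref{t:C} determines all the irreducible unitary representations of the complex group with that orbit. The members of $Exc$ carry a $*$.

\begin{small}
\begin{center}
\begin{tabular}{|c|l|}
\hline
{\bf Type}&{\bf Rigid orbits}\\
\hline
$G_2$&$A_1,\ *\wti A_1$\\
\hline
$F_4$&$A_1,\ \wti A_1,\ A_1+\wti A_1,\ A_2+\wti A_1,\ *\wti A_2+A_1$\\
\hline
$E_6$&$A_1,\ 3A_1,\ 2A_2+A_1$\\
\hline
$E_7$&$A_1,\ 2A_1,\ (3A_1)',\ 4A_1,\ A_2+2A_1,\ 2A_2+A_1,\ *(A_3+A_1)'$\\
\hline
$E_8$&$A_1,\ 2A_1,\ 3A_1,\ 4A_1,\ A_2+A_1,\ A_2+2A_1,\ A_2+3A_1,\ 2A_2+A_1,$\\
&$*A_3+A_1,\ 2A_2+2A_1,\ A_3+2A_1,\ D_4(a_1)+A_1,\ A_3+A_2+A_1,$\\
&$2A_3,\ A_4+A_3,\ *A_5+A_1,\ *D_5(a_1)+A_2$\\
\hline
\end{tabular}
\end{center}
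\end{small}

\end{document}
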